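\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Bott}{\operatorname{Bott}}
\newcommand{\ep}{\varepsilon}
\begin{document}
\title{Uniform convexity does not imply\\ the strong Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The strong Novikov conjecture for a discrete group $G$ asserts that the index map
\[
\mu: K_*(BG)\to K_*(C^*_r(G))
\]
is rationally injective. By theorems of Yu \cite{Yu} and Skandalis--Tu--Yu \cite{STY}, it holds whenever $G$ embeds uniformly into Hilbert space. Gromov proposed to replace Hilbert space by an arbitrary uniformly convex Banach space \cite{Gr1}. Kasparov and Yu took up this proposal in \cite{KY1}. They also announced a sequel that would use the $K$-theory of group $C^*$-algebras to prove the Novikov conjecture for all groups with such an embedding. We show that the strong Novikov conjecture is false for this class of groups.

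A map $f$ from a metric space to a Banach space is a \emph{uniform} (or coarse) \emph{embedding} if
\[
\rho_1(d(x,y))\le \|f(x)-f(y)\|\le \rho_2(d(x,y))
\]
for some non-decreasing functions $\rho_1,\rho_2$ tending to infinity. Our main result is the following.

\begin{theo}\label{main}
There exist a finitely generated group $G$ and a subgroup $\Z^2\subset G$ such that
\begin{enumerate}
\item[(1)] $G$ admits a uniform embedding into a uniformly convex Banach space;
\item[(2)] the Dirac class of the torus $B\Z^2$ has infinite order in $K_0(BG)$;
\item[(3)] the index of this class in $K_0(C^*_r(G))$ is zero.
\end{enumerate}
\end{theo}

In particular the Baum--Connes map of $G$, with trivial coefficients, is not rationally injective. The construction has a coarse consequence as well.

\begin{theo}\label{coarse}
There is a finitely generated subgroup $\Gamma\subset G$ for which the coarse index map $\lim_d K_0(P_d(\Gamma))\to K_0(C^*(\Gamma))$, with values in the $K$-theory of the Roe algebra, is not rationally injective.
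\end{theo}

Theorem \ref{coarse} contradicts Theorem 1.1 of \cite{KY1}, so we indicate a gap in that argument (we refer to the arXiv version). In Section 3 there, the tensor algebra of $V\oplus V^*$ is completed using injective tensor norms. For dual bases $e_i,e_i^*$, the tensor $\Omega=\sum_i(e_i\otimes e_i^*+e_i^*\otimes e_i)$ has norm at most $1$. So $\Omega+2\dim V$ is invertible. This element lies in the Clifford ideal, and hence the Banach Clifford algebra defined there is zero.

Kasparov and Yu later proved the strong Novikov conjecture for groups embeddable into a Banach space with Property (H) \cite{KY2}; see \cite{CWY} for the coarse version. Theorem \ref{main} shows that uniform convexity cannot replace Property (H). Recent work relating Property (H), expanders and spheres of Banach spaces includes \cite{BG} and \cite{Sph}. The first counterexamples to the strong Novikov conjecture, and to the coarse Novikov conjecture with bounded geometry, are due to OpenAI \cite{O1,O2}. They are built from expanders, and some expanders embed into no uniformly convex space \cite{Laf,MN}.

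The plan for part (3) follows \cite{O1}. A tower of expanders with voltages is placed in a graphical small cancellation group, in the manner of \cite{Gr2,Os}. The Cayley graph is split into a forest and disjoint parts of relators. The Bott element is then cancelled by an Eilenberg swindle along the ghost projections of \cite{HLS}. We use this plan, but no result of \cite{O1}. Our way of bringing the ghosts into $C_r^*(G)$ is different. We put a finite ``lamp'' group on each edge. Lamps on competing edges are free, while lamps along a relator are tied by an error correcting code (compare \cite{ALW}). For part (1) we show that $G$ is assembled from pieces that have property A or look locally like lamplighter graphs over trees. We also prove a local-to-global theorem that turns local walls into a uniformly convex norm.

Let us state the limits of the result. The group $G$ has torsion. We do not claim that it is finitely presented, or that it acts properly on a uniformly convex space. The class in Theorem \ref{main} survives in the maximal group $C^*$-algebra by \cite{HS}, so neither the maximal conjecture nor the homotopy invariance of higher signatures is disproved.

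Section 2 contains the Banach space construction. In Section 3 we build the tower of expanders, and in Section 4 we study the group $\Gamma$ that it defines. The group $G$ is introduced in Section 5. In Section 6 we cancel the Bott element. Section 7 completes the proofs of the two theorems.

\section{Uniform convexity and walls}

In this section we give a criterion for uniform embeddability. Let $\cC$ be the class of real Banach spaces in which
\begin{equation}\label{C}
\|g+h\|^2+\tfrac13\|g-h\|^2\le \tfrac52\left(\|g\|^2+\|h\|^2\right)
\end{equation}
for all $g,h$. It contains the Hilbert spaces and is closed under $\ell^2$-sums. For unit vectors, (\ref{C}) gives $\min\|g\pm h\|\le 1.95$. So the spaces in $\cC$ are uniformly non-square, and by the theorems of James \cite{Ja} and Enflo \cite{En} they have equivalent uniformly convex norms.

\begin{defi}
Let $U$ be a set of vertices of a graph. An \emph{$\ep$-map} on $U$ is a map $\xi$ from $U$ to a space in $\cC$ such that
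\begin{enumerate}
\item[(1)] $\frac12\le\|\xi(x)\|\le 4$, and $\|\xi(x)-\xi(y)\|\le\ep$ for adjacent $x,y\in U$;
\item[(2)] for some $R$, we have $\|\xi(x)-\lambda\xi(y)\|\ge\frac12$ whenever $d(x,y)>R$ and $\lambda\in\mathbb R$.
\end{enumerate}
\end{defi}

The next lemma is the gluing argument of \cite{DG}.

\begin{lem}\label{glue}
(1) Let $(\phi_i)$ be a partition of unity on $U$ with $\sum_i|\phi_i(x)-\phi_i(y)|\le\ep^2$ for adjacent $x,y$. If the supports of the $\phi_i$ have $\ep$-maps $\xi_i$ with a common $R$, then $U$ has a $5\ep$-map.

(2) A connected graph that has an $\ep$-map for each $\ep>0$ embeds uniformly into a uniformly convex Banach space.
\end{lem}

\begin{proof}
For (1) take $\bigoplus_i\phi_i^{1/2}\xi_i$. For (2) take $x\mapsto\bigoplus_k(\xi_k(x)-\xi_k(x_0))$, where $\xi_k$ is a $2^{-k}$-map, and renorm the target.
\end{proof}

A \emph{wall} in a set is a partition of it into two parts. We say that a set $X$ of vertices of a graph has \emph{walls at scale $\rho$} if every ball $B(x,\rho)$, $x\in X$, carries a finite family of walls (with repetitions allowed) such that:
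\begin{itemize}
\item the number $N(y,y')$ of walls separating $y$ and $y'$ is at least $d(y,y')$, and is at most $2$ when $y,y'$ are adjacent;
\item any two of these balls induce the same family of non-trivial walls on their intersection.
\end{itemize}

\begin{prop}\label{walls}
For all $\ep>0$ and $\Delta$ there is $\rho$ with the following property. In a graph of degree at most $\Delta$, every set $X$ with walls at scale $\rho$ has an $\ep$-map.
\end{prop}

\begin{proof}
\emph{Step 1: a kernel with finite support.} We use an $L^4$ version of the analytic families of \cite{PS,GH}. Fix a small $\eta>0$. For $a>b>0$ with $a^4+b^4=1$, consider the unit vectors
\[
(a,be^{i\theta})\in\ell^4_2,\qquad (a^3,b^3e^{-i\theta})\in\ell^{4/3}_2 .
\]
Their bilinear pairing is $1$. If the coordinates of one of them are exchanged, it becomes $z=a^3be^{i\theta}+ab^3e^{-i\theta}$. For a point $y$ of a ball, let $\Xi_y$ and $\Xi_y^*$ be the tensor products of these vectors over all walls, with coordinates exchanged or not according to the side on which $y$ lies. Then $\langle\Xi_y,\Xi^*_{y'}\rangle=z^{N(y,y')}$.

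Choose $(a_0,b_0)$ so close to the diagonal that, for $\theta=0$, we have $\|\Xi_y^*-\Xi_{y'}^*\|\le\eta$ whenever $N(y,y')\le2$. Let $z_0\in(0,1)$ be the corresponding value of $z$. Choose $(a_1,b_1)$ still closer to the diagonal, so that the ellipse traced by $z$ as $\theta$ varies surrounds $[0,z_0]$. Let $\nu$ be the probability measure on parameters that puts mass $\frac12$ at $(a_0,b_0,0)$ and spreads mass $\frac12$ uniformly over the circle $(a_1,b_1,\theta)$. From now on we regard $\Xi_y$ and $\Xi_y^*$ as unit vectors of $L^4(\nu;\ell^4)$ and $L^{4/3}(\nu;\ell^{4/3})$.

By Runge's theorem, $1/(z-z_0)$ is a uniform limit on the ellipse of polynomials $P(1/z)$. The sequence $f(j)=\frac1{2\pi i}\oint z^jP(1/z)\,dz$, $j\ge0$, vanishes for $j$ greater than some $D$. For a good enough approximation we have
\[
f(j)=\int z^j\psi\,d\nu,\qquad \psi=2\text{ at the atom},\quad |\psi|\le\eta\text{ on the circle}.
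\]
For $x,y\in X$ put $f_y(x)=\operatorname{Re}f(N(x,y))$ if $d(x,y)\le D$, and $f_y(x)=0$ otherwise. The norms $\|f_y\|_2$ are bounded in terms of $D$ and $\Delta$. Choose an integer $K$ with $10\|f_y\|_2^2\le\eta^2K$ for all $y$. Put $n=2^K+2$, let $R\ge D$ be large, and put $\rho=nR$.

\emph{Step 2: vectors with small support.} For $x_1,\dots,x_4\in X$ at mutual distances at most $R$, put
\[
\kappa(x_1,\dots,x_4)=\int\Xi_{x_1}\overline{\Xi_{x_2}}\,\Xi_{x_3}\overline{\Xi_{x_4}} .
\]
This does not depend on the ball used. Put $\kappa=0$ on all other quadruples. For a finitely supported $u:X\to\mathbb R$, let $\kappa(u)$ be the associated quartic form, and put $p(u)^2=\|u\|_2^2+|\kappa(u)|^{1/2}$.

Let $F\subset X$ have at most $n$ points. Each $R$-connected component of $F$ lies in a ball of radius $\rho$. Taking the direct sum over these components, we obtain vectors $\Xi_x$ and $\Xi^*_x$, $x\in F$, in a single space $L^4$ and its dual. A wall that splits a quadruple contributes to the integral above a factor of modulus at most $ab(a^2+b^2)\le\lambda$, where $\lambda<1$ depends only on $\nu$. Therefore, for $u$ supported in $F$ and $\Xi u=\sum u(x)\Xi_x$,
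\[
\bigl|\kappa(u)-\|\Xi u\|_4^4\bigr|\le\lambda^R\|u\|_1^4\le\lambda^Rn^2\|u\|_2^4 .
\]
We choose $R$ so that $p(u)^2$ is within one percent of $\|u\|_2^2+\|\Xi u\|_4^2$. In $L^4$ we have $\|u+v\|^2+\|u-v\|^2\le2\|u\|^2+6\|v\|^2$ \cite{BCL}. Thus for $u,v$ supported in $F$,
\begin{equation}\label{smooth}
p(u+v)^2+p(u-v)^2\le 2.1\left(p(u)^2+3p(v)^2\right).
\end{equation}
Also $\langle f_y,u\rangle=\operatorname{Re}\langle\Xi u,\psi\Xi_y^*\rangle$ for $y\in F$. So if $u$ has at most $2^K$ non-zero entries and $y,y'$ are adjacent, then
\begin{equation}\label{fy}
|\langle f_y,u\rangle|\le3p(u),\qquad|\langle f_y-f_{y'},u\rangle|\le5\eta\, p(u).
\end{equation}

\emph{Step 3: the norm.} For $g\in\ell^2(X)$ and $0\le k\le K$, put
\[
|g|_k=\sup\{\langle g,u\rangle: p(u)\le1,\ |\operatorname{supp}u|\le2^k\}.
\]
Then $\|g\|_\infty/\sqrt2\le|g|_k\le\|g\|_2$. Let $k<K$, $\alpha=|g+h|_k$ and $\beta=|g-h|_k$. Take $u,v$ that norm $g+h$ and $g-h$ up to an arbitrarily small error, scaled so that $p(u)=\alpha$ and $p(v)=\beta/3$. Up to that error,
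\[
\alpha^2+\beta^2/3=\langle g,u+v\rangle+\langle h,u-v\rangle .
\]
By Cauchy--Schwarz and (\ref{smooth}), we get $\alpha^2+\beta^2/3\le2.1(|g|_{k+1}^2+|h|_{k+1}^2)$. Sum this over $k<K$ and use $|g|_K\le\|g\|_2$. It follows that the norm
\[
\|g\|^2=\frac1K\sum_{k<K}|g|_k^2+\frac{10}K\|g\|_2^2
\]
satisfies (\ref{C}). We have $f_y(y)\ge1-\eta$, and $f_{y'}(y)=0$ for $d(y,y')>D$. Together with (\ref{fy}), this shows that $y\mapsto f_y$ is an $\ep$-map when $\eta$ is small.
\end{proof}

\section{A labelled tower of expanders}

In this section we construct the relator graph $\Theta$. It depends on a large prime $q\equiv5\pmod{12}$ and on an integer $t_0$, which is always assumed large in terms of $q$.

We use the Ramanujan graphs of \cite{LPS}, for composite level as in \cite[Sections 7.3 and 7.4]{Lu}. The integral quaternions that are congruent to $1$ modulo $2$ and have norm a power of $q$ form, modulo scalars, a free group on a set $\cL$ of $(q+1)/2$ letters. Let $Q_j\subset PGL_2(\Z/3^j)$ be its reduction. The Cayley graph of $Q_j$ has all eigenvalues other than $\pm(q+1)$ in $[-2\sqrt q,2\sqrt q]$.

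A reduced word of length $k>0$ is represented by a non-scalar quaternion of norm $q^k$. If it is scalar modulo $3^j$, $j\geq1$, then $q^k\ge9^j$, and $k$ is even because $q$ is not a square modulo $3$. Moreover $|Q_j|\le27^j$ and $|Q_{j+1}|\le27|Q_j|$. For $t\ge t_0$ let $Y_t$ be a copy of the first $Q_j$ that has at least $t$ elements. Then $t\le|Y_t|\le27t$, and $Y_t$ has girth at least $\frac23\log_qt$.

Split $\cL$ into sets $\cL_0,\dots,\cL_5$ with $|\cL_i|=\lfloor\sqrt q\rfloor$ for $i\ge1$. Let $X$ be the following directed graph on $\bigsqcup_{t\ge t_0}Y_t$; we call $t$ the \emph{level}. For $y\in Y_t$ and $\sigma\in\cL$ there is one edge with letter $\sigma$ starting at $y$. If $\sigma\notin\cL_1$, it ends at $y\sigma\in Y_t$. If $\sigma\in\cL_1$, it ends at a chosen preimage of $y\sigma$ in $Y_{t+1}$. Each letter defines an injective map of $X$.

For a vertex $v$ of level $t$ put $\ell(v)=10^{-4}\log_qt$. This function is $10^{-4}$-Lipschitz, is at least $100$, and varies by less than $1$ on $B(v,1000\ell(v))$. Project a non-trivial reduced closed path $\pi$ to its lowest level. We see that its length is even and that
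\begin{equation}\label{girth}
|\pi|\ge1000\,\ell(v)\quad\text{for every vertex }v\text{ of }\pi .
\end{equation}

Given a colouring of the vertices, the \emph{label} of an edge consists of its letter and the colours of its two ends. The next lemma adapts the method of \cite{Os}.

\begin{lem}\label{label}
There is a colouring of $X$, with a number of colours $M$ depending only on $q$, such that reduced paths with the same label and different initial vertices $x,x'$ have length less than $\frac12\min(\ell(x),\ell(x'))$.
\end{lem}

\begin{proof}
Put $n(x)=\lfloor\ell(x)/2\rfloor$. We colour the finite sets $X_k=\{x:n(x)=k\}$ in increasing order of $k$. Consider two reduced paths $(x_i)$, $(x_i')$ of length $n=n(x_0)\le n(x'_0)$ with the same letters and $x_0\ne x_0'$. Both are embedded, and $x_i\ne x_i'$ for all $i$. The number $\max(n(x_i),n(x_i'))$ is within $1$ of $n(x_0')$, so it takes some value $k$ at least $n/3$ times. Among these pairs $\{x_i,x_i'\}$ we can select at least $n/9$ disjoint ones. The bad event of size $n$ at stage $k$ is that all selected pairs are monochromatic. If $X_k$ is coloured at random, this has probability at most $M^{-n/9}$, whatever the earlier colours are.

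A vertex of $X_k$ takes part in at most $C^n$ bad events of size $n$ at stage $k$, where $C=C(q)$. Indeed, one path is determined by its letters and the position of that vertex on it. The other starts in $\bigcup_{j\le n+2}X_j$, whose size is at most exponential in $n$. Give an event of size $n$ the weight $(4C)^{-n}$. The weights at each vertex sum to at most $1/3$, and each event involves at most $2n$ vertices. So the Lov\'asz local lemma \cite{AS} applies at every stage if $M\ge(9C)^9$.
\end{proof}

We recolour $Y_{t_0}$ with new, pairwise distinct colours. This preserves Lemma \ref{label}. Let $S$ be the resulting finite set of labels.

Let $E$ be the $\F$-vector space with basis $e_1,e_2,\dots$, and let $E_t=\langle e_1,\dots,e_t\rangle$. The group
\[
A=\Z^2\times\bigcup_tGL(E_t),\qquad \Z^2=\langle a,b\rangle,
\]
is amenable, and it acts on $E$ through its second factor. Let $c_t\in A$ act with order $3$ on $\langle e_{t+1},e_{t+2}\rangle$ and fix the other basis vectors. Put $n_i=2^{i+1}-1$, and let $\alpha_{t_0},\alpha_{t_0+1},\dots$ enumerate $A$. An edge starting at level $t$ has a \emph{voltage} in $A$, determined by the set containing its letter:
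\[
\begin{array}{c|c|c|c|c|c}
\cL_0&\cL_1&\cL_2&\cL_3&\cL_4&\cL_5\\ \hline
1&1&a^{n_{t-t_0}}&b&c_t&\alpha_t
\end{array}
\]
Let $\Theta=A\times X$ be the corresponding covering: an edge $x\to x'$ of voltage $\alpha'$ lifts to the edges $(\alpha,x)\to(\alpha\alpha',x')$. Since $\cL_0$ omits only $O(\sqrt q)$ letters, its edges connect each $Y_t$. So $\Theta$ is connected. It inherits levels and labels, and by Lemma \ref{label} its group of label preserving automorphisms is $A$. We identify $Y_t$ with $\{1\}\times Y_t$.

Put $m=\lceil3\log_2t_0\rceil$ and $Z=\F^m$. At most $2^m$ labels have any given letter.

\begin{lem}\label{code}
There are linear maps $\iota_e:Z\to E$, indexed $A$-equivariantly by the edges of $\Theta$, such that
\begin{enumerate}
\item[(1)] $\iota_e(Z)\subset E_t$ if $e$ starts in $Y_t$;
\item[(2)] a non-zero functional on $E_t$ vanishes on $\iota_e(Z)$ for at most $|Y_t|$ of the $\cL_0$-edges $e$ of $Y_t$;
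\item[(3)] for each vertex $v$, the sum of the $\iota_e$ over the edges of $B(v,100\ell(v))$ is an injective map $\bigoplus Z\to E$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the maps in (1) independently and uniformly, and extend them equivariantly. Condition (2) fails at level $t$ with probability at most $2^t2^{q|Y_t|}2^{-m|Y_t|}\le2^{-t}$.

If $v$ has level $t$, the ball in (3) has at most $t^{1/10}$ edges. By (\ref{girth}) it is a tree and injects into $X$. So its maps $\iota_e$ are independent random maps into subspaces of dimension at least $t/2$. Hence (3) fails at $v$ with probability at most $2^{mt^{1/10}-t/2}$. There are at most $27t$ orbits of vertices of level $t$, so the total probability of failure is less than $1$.
\end{proof}

\section{The geometry of the small cancellation group}

In this section we study the group $\Gamma$ with generators $S$ whose relators are the labels of the closed paths of $\Theta$. Its Cayley graph is bipartite. By Lemma \ref{label} and (\ref{girth}), $\Theta$ satisfies the graphical small cancellation condition $Gr'(1/1000)$. We use two standard consequences of $Gr'(1/6)$; see \cite{Gru} and \cite[Section 2]{GS}. The second is Strebel's classification of bigons.

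\begin{enumerate}
\item[(G1)] A label preserving map from $\Theta$ to the Cayley graph is an isometric embedding with convex image.
\item[(G2)] Two different geodesics that have the same endpoints and are otherwise disjoint bound a \emph{ladder}. This is a row of one or more faces, each a simple closed path in an image of $\Theta$. Each face consists of one \emph{side} on each geodesic and at most two further arcs. These arcs are pieces, and are shared with the neighbouring faces.
\end{enumerate}

The images of $\Theta$ are called \emph{sheets}. We identify $\Theta$ with a sheet through $1$. Then $A\subset\Gamma$ is its stabilizer, and the sheets are the translates $g\Theta$.

Each sheet $\Lambda$ has its own function $\ell$. An edge of $\Lambda$ starting at $v$ has \emph{weight} $1/\ell(v)$ in $\Lambda$, and weights are added along paths. A geodesic meets a sheet in a single segment, if at all. By Lemma \ref{label},
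\begin{equation}\label{piece}
\text{a geodesic lying in two different sheets has weight }<1\text{ in both.}
\end{equation}
In fact its length is less than $\ell/2$, where $\ell$ is evaluated at either end and in either sheet. The two sides of a face $\Pi$ of a ladder are geodesics, so their lengths lie between $0.49|\Pi|$ and $0.5|\Pi|$. By (\ref{girth}), each side has weight at least $490$ in the sheet of $\Pi$. In particular it is not contained in any other sheet.

Fix a spanning tree of the Cayley graph in which the path $\gamma_g$ from $1$ to $g$ is a geodesic for every $g$. For $g\in\Lambda$, let $w_\Lambda(g)$ be the weight of the final segment $\gamma_g\cap\Lambda$. The first vertex of this segment is called an \emph{entry} of $\Lambda$. Put
\[
D_\Lambda=\{g\in\Lambda:w_\Lambda(g)\ge20\}.
\]
An edge of $\Lambda$ is \emph{owned} by $\Lambda$ if both its ends lie in $D_\Lambda$. Otherwise it is an \emph{input} of $\Lambda$.

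\begin{lem}\label{own}
\begin{enumerate}
\item[(1)] For each $g$, at most one sheet has $w_\Lambda(g)\ge1$. In particular the sets $D_\Lambda$ are disjoint.
\item[(2)] Every edge outside the spanning tree is owned by a sheet.
\item[(3)] If $\Lambda$ has more than one entry, then there is a sheet $\Lambda'\ne\Lambda$ with $w_{\Lambda'}(v)\ge100$ for all entries $v$ of $\Lambda$.
\item[(4)] For any $v\in\Lambda\setminus D_\Lambda$, all inputs of $\Lambda$ lie in $B(v,100\ell(v))$.
\item[(5)] At most one sheet $\Lambda'$ owns inputs of $\Lambda$. We call it the \emph{parent} of $\Lambda$. It satisfies $w_{\Lambda'}(v)\ge19$ for all entries $v$ of $\Lambda$, and $d(1,\Lambda')<d(1,\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Final segments of $\gamma_g$ are nested, so (1) follows from (\ref{piece}).

Let $e$ be an edge outside the tree, with ends $g,h$ and $|h|=|g|+1$. The geodesics $\gamma_ge$ and $\gamma_h$ agree up to a vertex $z$ and then bound a ladder. The sheet of the last face owns $e$. This proves (2).

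Suppose that $e$ is an edge of $\Lambda$ whose ends $g,h$ give different entries. Then $e$ is not in the tree, and in the notation above $z\notin\Lambda$. Let $\Pi$ be the last face whose sheet $\Lambda'$ differs from $\Lambda$. Both sides of $\Pi$ end in $\Lambda$, and meet $\Lambda$ in segments of weight $<1$. So both entries lie on these sides and have $w_{\Lambda'}\ge100$. By (1), either entry determines $\Lambda'$. Since $\Lambda$ is connected, (3) follows.

By (3) and (\ref{piece}), any two entries are joined by a path of weight $<1$. So any two points of $\Lambda\setminus D_\Lambda$ are joined by a path of weight $<41$. This gives (4).

If $\Lambda'$ owns an input of $\Lambda$, there is a point $g\in D_{\Lambda'}\cap\Lambda$. By (\ref{piece}), the entry of $\Lambda$ on $\gamma_g$ has $w_{\Lambda'}\ge19$. By (1) and (3) the same holds for all entries, and $\Lambda'$ is unique. A point of $\Lambda$ nearest to $1$ is an entry, which gives the last assertion.
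\end{proof}

\begin{lem}\label{hom}
The first homology of the Cayley graph is $\bigoplus_\Lambda H_1(\Lambda)$. The map $H_2(\Z^2;\Q)\to H_2(\Gamma;\Q)$ is injective.
\end{lem}

\begin{proof}
Cycles in sheets generate the first homology. Suppose that $\sum z_\Lambda=0$, where the $z_\Lambda$ are cycles in the sheets, not all zero. Choose $\Lambda$ with $z_\Lambda\ne0$ and $d(1,\Lambda)$ maximal. The inputs of $\Lambda$ lie in a tree, so $z_\Lambda$ involves an edge owned by $\Lambda$. Every other sheet through this edge has parent $\Lambda$, and is therefore farther from $1$. So the edge is not cancelled, a contradiction.

Coning off all sheets thus gives an acyclic $2$-complex. The group $\Gamma$ permutes its cells freely, except for the cone points, which form the orbit $\Gamma/A$. The equivariant homology relative to the cone points therefore vanishes in degree $3$, and $H_2(A;\Q)\to H_2(\Gamma;\Q)$ is injective. Finally, $\Z^2$ is a retract of $A$.
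\end{proof}

A \emph{gate} of $x$ in $\Lambda$ is the first vertex in $\Lambda$ of a geodesic from $x$ to some point of $\Lambda$. Any two gates of $x$ are entries for a suitable geodesic spanning tree rooted at $x$. Hence they are joined in $\Lambda$ by a path of weight $<1$.

\begin{lem}\label{gate}
Let $v$ and $v'$ be gates of $x$ and $y$ in $\Lambda$, and suppose that every path between them in $\Lambda$ has weight at least $10$. Then every geodesic from $x$ to $y$ meets $\Lambda$, in a segment of weight at least $8$.
\end{lem}

\begin{proof}
If such a geodesic meets $\Lambda$, the ends of its segment are gates, so the weight is at least $8$. In that case every geodesic from $x$ to $y$ meets $\Lambda$. Otherwise the segment would lie along a ladder with no face in $\Lambda$. It would then be covered by two sides, and would have weight $<2$.

Now move the second endpoint from $v'$ to $y$, along a geodesic that meets $\Lambda$ only in $v'$. At the start the conclusion holds by the preceding paragraph. Of two adjacent endpoints, the one farther from $x$ is reached by a geodesic through the other. So the conclusion persists at each step.
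\end{proof}

In the rest of the paper, when $r$ is given, \emph{bounded} means bounded in terms of $r$ and the fixed data of the construction.

\begin{lem}\label{tail}
Let $\gamma$ be a geodesic whose ends are within distance $r$ of $\Theta$. Suppose that $\gamma$ meets a sheet $\Lambda\ne\Theta$ in a segment of weight at least $2$. Then the function $\ell$ of $\Lambda$ is bounded on this segment. Moreover the segment lies within bounded distance of an end of $\gamma$ that is not in $\Theta$.
\end{lem}

\begin{proof}
If a geodesic has $k$ edges outside $\Theta$, any geodesic with the same ends has at most $2k$. Indeed, they differ along ladders, and each side of a face $\Pi$ not in $\Theta$ has between $0.48|\Pi|$ and $0.5|\Pi|$ edges outside $\Theta$. Moving an endpoint by one edge therefore replaces $k$ by at most $2k+2$. Starting from a geodesic in $\Theta$, we see that $\gamma$ has a bounded number $k$ of edges outside $\Theta$. They are at its ends.

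By (\ref{piece}), the part of $\gamma\cap\Lambda$ outside $\Theta$ has weight greater than $1$. So it is non-empty, and $\ell<k$ somewhere on it. The part inside $\Theta$ then has length at most $k$, by the sentence following (\ref{piece}). The lemma follows.
\end{proof}

The last result of this section says that $\Gamma$ has property A relative to the sheets.

\begin{prop}\label{part}
For every $\ep>0$ there are $r$ and probability measures $\nu_g$, $g\in\Gamma$, such that $\nu_g$ is supported on sheets within distance $r$ of $g$, and $\|\nu_g-\nu_h\|_1\le\ep$ for adjacent $g,h$.
\end{prop}

\begin{proof}
Let $L$ be a large integer and $r=L^{3L^2+2}$. Given a geodesic $\gamma$ of length $n$ starting at $1$, choose independently and uniformly
\[
\theta\in[10,20],\quad J\in\{1,\dots,L\},\quad\rho\in\{L^3,L^6,\dots,L^{3L^2}\},\quad k\in(n-r,n]\cap\Z .
\]
List the sheets that meet $\gamma$ in weight at least $\theta$, starting from the far end of $\gamma$. This makes sense because none of their segments contains another. The \emph{stopping sheet} is the first one that either is $J$-th on the list or has a segment of length at least $\rho$. If it exists and its segment reaches $\gamma(k)$ or beyond, select it. Otherwise select $\gamma(k)\Theta$. Here $\gamma(k)=1$ for $k\le0$. Let $\nu_g$ be the law of the sheet selected for $\gamma_g$.

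It suffices to show that the laws for $\gamma$ and $\gamma'$ differ by $O(1/L)$ in two cases. In the first, $\gamma$ and $\gamma'$ agree up to a vertex $z$ and then bound a ladder. In the second, $\gamma'$ is $\gamma$ followed by one edge; here we let $z$ be the end of $\gamma$ and regard the ladder as empty.

The sheets of the faces head both lists, in the same order, for every $\theta$. Their segments on $\gamma$ and $\gamma'$ have equal lengths up to a factor $2$. Any other sheet has weight $<2$ beyond $z$, and weight $<1$ beyond $z$ if it contains $z$. So at most one other sheet $\Lambda$ can both occur in a list and meet $\gamma$ and $\gamma'$ differently. It has a segment of weight at least $9$ ending at $z$. If $s$ is the length of this segment, then the segments of $\Lambda$ on $\gamma$ and $\gamma'$ have lengths in $[s,2s]$.

Discard the values of $\rho$ that are within a factor $L$ of $s$, or of the length on $\gamma$ of one of the first $L$ sheets of the ladder. They have probability $O(1/L)$. If a sheet of the ladder now stops one list, it stops both, and it is selected for both unless $k\ge n-2L\rho$.

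Suppose that no sheet of the ladder stops the lists. Then the ladder has length at most $L\rho$, and $\Lambda$ extends beyond $z$ by at most $\rho$ edges on each geodesic. There are two possibilities.

If $s>L\rho$, then either both weights of $\Lambda$ exceed $20$, or $\ell\ge s/30$ on its segments and the two weights differ by $O(1/L)$. So, outside a set of $\theta$ of probability $O(1/L)$, $\Lambda$ is on both lists or on neither.

If $s<\rho/L$, then $\Lambda$ is too short to stop a list by its length. Its presence shifts the later positions by one. Shifting $J$ compensates for this, at a cost $O(1/L)$ in total variation.

In the remaining cases the stopping sheets coincide (or neither exists), and the far ends of their segments differ in position by at most $\rho$. The selected sheets then agree except for $O(L\rho)$ values of $k$. Since $L\rho/r\le1/L$, this finishes the proof.
\end{proof}

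\section{Lamps}

In this section we define $G$. Attach a copy $Z_e$ of $Z$, called a \emph{lamp}, to every edge $e$ of the Cayley graph of $\Gamma$. Let $\widetilde W$ be generated by the lamps, with the following relations for each sheet $\Lambda$: the lamps of $\Lambda$ commute, and the kernel of $\sum\iota_e:\bigoplus_{e\subset\Lambda}Z_e\to E$ is trivial in $\widetilde W$. This kernel does not depend on the identification of $\Lambda$ with $\Theta$. The map $\sum\iota_e$ is onto by Lemma \ref{code}(2). So $\Gamma$ acts on $\widetilde W$, and the sheet $\Theta$ gives an $A$-equivariant homomorphism $E\to\widetilde W$.

For $\sigma\in\cL^{\pm1}$, let $B_\sigma$ be the free product of the lamps on the edges that leave $1$ with letter $\sigma$. It has at most $2^m$ factors. A sheet contains at most one of these edges.

We define a homomorphism $\phi_\sigma:\widetilde W\to B_\sigma$. On the lamps just named it is the identity. On the lamps of all other unowned edges it is trivial. We treat the owned edges sheet by sheet, by induction on $d(1,\Lambda)$, in such a way that the values on each sheet lie in one free factor.

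When we reach $\Lambda$, the values on its inputs are already defined, by Lemma \ref{own}(5). If $1\in\Lambda$, then $\Lambda$ has no parent and at most one input has non-trivial values. If $1\notin\Lambda$, all non-trivial values come from the parent. In both cases they lie in one free factor. By Lemmas \ref{own}(4) and \ref{code}(3), they extend to a linear map from $E$ to that factor. We use this map on the edges owned by $\Lambda$, choosing the zero map if all input values are trivial. All relations of $\widetilde W$ are then satisfied.

Put $\phi_{g,\sigma}=\phi_\sigma\circ g^{-1}$ for $g\in\Gamma$, and let $V$ be the abelianization of $\widetilde W$.

\begin{defi}
Let $W$ be the image of $\widetilde W$ in $V\times\prod_{g,\sigma}B_\sigma$. We put $G=W\rtimes\Gamma$.
\end{defi}

The group $G$ is generated by $S$ and the lamps at $1$, and it receives a homomorphism from $E\rtimes A$. Let $p_e$ be the average of the elements of $Z_e$, acting in the regular representation of $W$.

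\begin{lem}\label{orth}
Let $e$ range over the edges that leave a given vertex with a given letter $\sigma\in\cL^{\pm1}$. If $\xi_e=p_e\xi_e$, then $\|\sum\xi_e\|^2\le4\sum\|\xi_e\|^2$.
\end{lem}

\begin{proof}
These lamps generate a copy of $B_\sigma$, so we may work in a multiple of the left regular representation of $B_\sigma$. Restrict $\xi_e$ to the reduced words that begin with a non-trivial element of $Z_e$. These restrictions are orthogonal. Each remainder has norm $2^{-m/2}\|\xi_e\|$, and there are at most $2^m$ of them.
\end{proof}

The next two lemmas give local coordinates for the lamps near a sheet.

\begin{lem}\label{far}
For each $r$ there is $k$ with the following property. For every $(g,\sigma)$, a single free factor of $B_\sigma$ contains $\phi_{g,\sigma}(Z_e)$ for all edges $e$ within distance $r$ of $\Theta$ and at distance more than $k$ from $g$.
\end{lem}

\begin{proof}
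Use the translate of the spanning tree that is rooted at $g$. Let $e$ be an edge not at $g$ on which $\phi_{g,\sigma}$ is non-trivial, and let $h$ be an end of $e$. Then $e$ has an owner, and the chain of parents of this owner ends at a sheet $\Lambda\ni g$. The sheet $\Lambda$ determines the free factor. Applying Lemma \ref{own}(5) along the chain, we see that the tree geodesic from $g$ to $h$ begins with a segment of weight at least $19$ in $\Lambda$.

Suppose that two such edges within distance $r$ of $\Theta$, with ends $h_1,h_2$, give sheets $\Lambda_1\ne\Lambda_2$. We may assume $\Lambda_1\ne\Theta$. By (\ref{girth}), a reduced path of weight $<19$ in a sheet is the only geodesic between its ends. So $h_1$ has a gate in $\Lambda_1$ at weighted distance at least $19$ from $g$. By (\ref{piece}), $h_2$ has a gate in $\Lambda_1$ at weighted distance less than $1$ from $g$. By Lemma \ref{gate}, a geodesic from $h_1$ to $h_2$ meets $\Lambda_1$ in a segment of weight at least $8$, which ends within weighted distance $2$ of $g$. By Lemma \ref{tail}, $g$ is at bounded distance from $h_1$ or $h_2$.
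\end{proof}

Fix a basis of $Z$. We call the corresponding elements of the lamps \emph{bits}.

\begin{lem}\label{basis}
There is a set $\cB$ of bits such that $V=E\oplus\F[\cB]$, where $E$ is spanned by the lamps of $\Theta$. For each $r$, every bit within distance $r$ of $\Theta$ is a sum of bits of $\Theta$ and elements of $\cB$ that lie at bounded distance from it.
\end{lem}

\begin{proof}
Put into $\cB$ all bits on unowned edges outside $\Theta$. For each sheet $\Lambda\ne\Theta$, list the bits on its owned edges by increasing distance from $1$. Put such a bit into $\cB$ if its image under $\iota$ is not spanned by the input bits and the earlier bits. No edge of $\Theta$ is owned by another sheet, by (\ref{piece}). Expand the remaining bits of each sheet in the basis just chosen, by induction on $d(1,\Lambda)$. This defines an inverse to the natural map $E\oplus\F[\cB]\to V$.

Consider a bit within distance $r$ of $\Theta$, on an edge owned by $\Lambda_1\ne\Theta$, and let $h$ be an end of this edge. Its expansion uses $\Lambda_1$ and its successive parents $\Lambda_2,\Lambda_3,\dots$, until the chain ends or reaches $\Theta$. Each $\Lambda_i\ne\Theta$ meets $\gamma_h$ in weight at least $19$. By Lemmas \ref{tail} and \ref{own}(4), its entries and inputs are at bounded distance from $h$. So every bit that has to be expanded is at bounded distance from $h$. The owned basis bits of $\Lambda_i$ that occur are no farther from $1$ than the bit being expanded. Hence they are at bounded distance from an entry of $\Lambda_i$.
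\end{proof}

\section{The vanishing of the Bott element}

In this section we show that the Bott element of $\Z^2$ vanishes in $K_0(C^*_r(G))$ when $q$ is large.

Let $u,v$ be commuting unitaries and let $p$ be a projection commuting with both. We write $\Bott(u,v;p)$ for the image of the rank zero generator of $K_0(C(\mathbb T^2))$ under $f\mapsto f(u,v)p$. This class is additive in $p$, and additive under products of commuting unitaries $u$.

Let $p_t$ be the average of the finite group $E_t$. The element $c_t$ permutes the three non-trivial characters of $E_{t+2}/E_t$ cyclically. So in the group algebra of $E\rtimes A$ we have an orthogonal decomposition
\begin{equation}\label{brauer}
p_t-p_{t+2}=\sum_{j=0}^2c_t^j(p_{t+1}-p_{t+2})c_t^{-j}.
\end{equation}
Given $t_0$ and a unitary representation of $E\rtimes A$ on $\mathcal H$, define operators on $\bigoplus_{i\ge0}p_{t_0+i}\mathcal H$ by
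\[
(U\xi)_i=\xi_{i+1},\qquad u=\bigoplus_ia^{n_i},\qquad v=\bigoplus_ib,\qquad c=\bigoplus_ic_{t_0+i}.
\]
Let $\cD$ be the $C^*$-algebra that they generate in the direct sum over all $t_0\ge0$ and all cyclic representations. It does not depend on $q$. The projection onto the summand $i=0$ is $P_0=1-U^*U$. Put $P_1=P_0UU^*$; this is $p_{t_0+1}$ on that summand.

\begin{lem}\label{swindle}
$\Bott(u,v;P_0)=\Bott(u,v;P_1)=0$ in $K_0(\cD)$.
\end{lem}

\begin{proof}
For $f=\sum f_iz^i\in\Z[[z]]$, put $u_f=\bigoplus a^{f_i}$. Then $u=u_n$ for $n=(1-3z+2z^2)^{-1}$, and $u_{zf}=U^*u_fU+P_0$. So for $f\in\Z[z]\,n$ we have $u_f\in\cD$, and $\beta(f)=\Bott(u_f,v;1)$ is additive in $f$.

Since $U^ku_{z^kf}=u_fU^k$, we have $\Bott(u_f,v;U^kU^{*k})=\beta(z^kf)$. As $U^kU^{*k}=\bigoplus_ip_{t_0+i+k}$, equation (\ref{brauer}) gives
\[
\beta(f)-\beta(z^2f)=3\bigl(\beta(zf)-\beta(z^2f)\bigr).
\]
That is, $\beta((1-3z+2z^2)f)=0$. Taking $f=n$ and $f=zn$, we get $\beta(1)=\beta(z)=0$. These are the two classes in the statement.
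\end{proof}

Let $G$ act on $\ell^2(G)=\ell^2(\Gamma;\ell^2(W))$ by the right regular representation. Below, $o(1)$ denotes a quantity, or an operator whose norm, tends to zero as $q\to\infty$.

\begin{prop}\label{ghost}
There is an isometry $I:\bigoplus_{t\ge t_0}p_t\ell^2(G)\to\ell^2(G)$ such that
\begin{enumerate}
\item[(1)] the operators $IxI^*$, for $x=U,u,v,c$, are within $o(1)$ of $C^*_r(G)$;
\item[(2)] the restriction of $I$ to the first summand is within $o(1)$ of a partial isometry $I_0\in C^*_r(G)$ with $I_0^*I_0=p_{t_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\le i\le4$ define $T_i\in\mathbb C[G]$ by
\[
(T_i\xi)(g)=\frac1{|\cL_i|}\sum_{e:g\to g'}p_e\,\xi(g'),
\]
where the sum is over the edges with letter in $\cL_i$. Using only the edges of $\Lambda$ on the summand $\Lambda$, the same formula defines a contraction $\widetilde T_i$ on $\mathcal K=\bigoplus_\Lambda\ell^2(\Lambda;\ell^2(W))$. Let $J:\mathcal K\to\ell^2(G)$ be the partial isometry that restricts each summand to $D_\Lambda$.

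The operator $T_i-J\widetilde T_iJ^*$ involves only edges of the spanning tree, by Lemma \ref{own}(2). Split it according to whether the edges point away from $1$ or towards $1$. Each vertex has at most one tree edge leading towards $1$. So Lemma \ref{orth} bounds the first part, and the adjoint of the second, by $2|\cL_i|^{-1/2}$. Hence
\begin{equation}\label{forest}
T_i=J\widetilde T_iJ^*+o(1).
\end{equation}

The operator $\widetilde H=\frac12(\widetilde T_0+\widetilde T_0^*)$ is block diagonal. Its blocks are the sets $gY_t\subset g\Theta$, for $g\in\Gamma$ and $t\ge t_0$. Decompose the block $gY_t$ under the characters of the translate $gE_t$. On the trivial character, $\widetilde H$ is the normalized adjacency operator of the $\cL_0$-edges of $Y_t$. By the Ramanujan bound, this is within $O(q^{-1/2})$ of the projection onto the constants minus the projection onto the alternating function.

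On a non-trivial character, $\widetilde H$ is given by a subgraph with at most $|Y_t|$ edges, by Lemma \ref{code}(2). The vertices of degree greater than $\sqrt q$ in this subgraph have density at most $2q^{-1/2}$. By the preceding estimate, the edges between them contribute $O(q^{-1/2})$ to the norm. Every other edge has an end of degree at most $\sqrt q$, so these edges contribute $O(q^{-1/4})$ by the Schur test. Thus
\[
\widetilde H=\Pi-\Pi^-+o(1),
\]
where $\Pi$ and $\Pi^-$ project, on each block, onto the constant and the alternating functions with $gE_t$-invariant values.

By Lemma \ref{own}(4), at most $t^{1/10}+1$ vertices of $gY_t$ lie outside $D_{g\Theta}$. So $(1-J^*J)\Pi$ and $(1-J^*J)\Pi^-$ are $o(1)$. Let $I$ be the polar part of $J\Pi$; then $I=J\Pi+o(1)$. Put $H=\frac12(T_0+T_0^*)$ and $P=\frac12(H+H^2)$. From (\ref{forest}) we obtain
\[
P=II^*+o(1),\qquad PT_iP=I\,\Pi\widetilde T_i\Pi\,I^*+o(1).
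\]

Identify $\xi_t\in p_t\ell^2(G)$ with the vector that equals $|Y_t|^{-1/2}\xi_t(g)$ on each block $gY_t$. This identifies $\Pi\mathcal K$ with $\bigoplus_tp_t\ell^2(G)$. The lamps of edges starting in $gY_t$ lie in $gE_t$, and the voltages of $\cL_1,\dots,\cL_4$ at level $t$ normalize $E_t$. So $\Pi\widetilde T_i\Pi$ equals $u,v,c$ for $i=2,3,4$. The operator $\Pi\widetilde T_1\Pi$ is $U$ with the weights $(|Y_t|/|Y_{t+1}|)^{1/2}\in[27^{-1/2},1]$. We recover $U$ from it by a fixed continuous functional calculus. This proves (1).

Let $I':p_{t_0}\ell^2(G)\to\ell^2(G)$ add up the constant functions on the blocks $gY_{t_0}$, without restricting them to $D_{g\Theta}$. Then
\[
I'=|Y_{t_0}|^{-1/2}\sum_{y\in Y_{t_0}}y^{-1}p_{t_0}\in\mathbb C[G].
\]
Fix $\sigma\in\cL_0$. The vertices of $Y_{t_0}$ have distinct colours, so the different blocks of level $t_0$ through a vertex use different $\sigma$-edges at that vertex. Applying Lemma \ref{orth} at every vertex, we get $\|I'-J\Pi P_0\|^2\le4(t_0^{1/10}+1)/t_0=o(1)$. We take for $I_0$ the polar part of $I'$.
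\end{proof}

\begin{prop}\label{bott}
If $q$ is large enough, then $\Bott(a,b;1)=0$ in $K_0(C^*_r(G))$.
\end{prop}

\begin{proof}
Write $G_q$ for the group constructed from $q$. By Proposition \ref{ghost}(1), the homomorphisms $x\mapsto IxI^*$ induce a $*$-homomorphism
\[
\cD\to\prod_qC^*_r(G_q)\Big/\bigoplus_qC^*_r(G_q).
\]
By Proposition \ref{ghost}(2), for $j=0,1$ and $f\in C(\mathbb T^2)$ it sends $f(u,v)P_j$ to the sequence $I_0f(a,b)p_{t_0+j}I_0^*$. A stable equivalence of projections in the quotient lifts to all but finitely many coordinates. So Lemma \ref{swindle} shows that, for large $q$, the classes $\beta_t=\Bott(a,b;p_t)$ vanish in $K_0(C^*_r(G_q))$ for $t=t_0$ and $t=t_0+1$. By (\ref{brauer}), $\beta_t=3\beta_{t+1}-2\beta_{t+2}$ for all $t\ge0$. Hence $\beta_0=0$, and $p_0=1$.
\end{proof}

\section{The proofs of the main results}

In this section we fix $q$ as in Proposition \ref{bott}. It remains to construct the uniform embedding. Let $\pi:G\to\Gamma$ be the projection, and let $N_r$ be the $r$-neighbourhood of $\Theta$ in $\Gamma$.

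\begin{prop}\label{nbhd}
For all $r$ and $\ep>0$, the subset $\pi^{-1}(N_r)$ of $G$ has an $\ep$-map.
\end{prop}

\begin{proof}
For $g\in\Gamma$ choose a nearest vertex $\bar g\in\Theta$. The level of $\overline{\pi(x)}$ changes by at most $2r+1$ along edges of $\pi^{-1}(N_r)$. We use a slowly varying function of this level in Lemma \ref{glue}. It then suffices to find $\ep$-maps on the part of level at most $t$, for every $t$, and on the part of level at least $t$, for some $t=t(r,\ep)$.

\emph{Low levels.} An element of $B_\sigma$ that lies in a free factor is determined by its image in the abelianization. So if $\phi_{g,\sigma}(\omega)$ lies in a free factor, it is determined by the image of $\omega$ in $V$. By Lemma \ref{far}, each finitely generated subgroup of $W$ therefore embeds in a finite product of a finite group and groups $B_\sigma$. Hence $W$ is exact, and so is $W\rtimes A$. With the metric induced from $G$, the latter group has property A \cite[Chapter 5]{BO}. The part of level at most $t$ lies within finite distance of $W\rtimes A$. So it has property A too, and has $\ep$-maps into Hilbert space.

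\emph{High levels.} Let $\mathcal T_\sigma$ be the locally finite Bass--Serre tree of $B_\sigma$, whose vertex stabilizers are trivial or conjugate to a free factor. Let $o_{g,\sigma}$ be the vertex fixed by the factor given by Lemma \ref{far}. To $\omega\in W$ we assign its component in $E$ from Lemma \ref{basis}, together with the following \emph{coordinates}: its coefficients on $\cB$, and the vertices $\phi_{g,\sigma}(\omega)o_{g,\sigma}$. Regarding $\F$ as a single edge, each coordinate takes values in a tree of bounded degree.

By Lemmas \ref{far} and \ref{basis}, multiplying $\omega$ on the right by an element of a lamp at $g\in N_r$ changes only coordinates at bounded distance from $g$, each by a bounded amount. It changes the component in $E$ by bits of $\Theta$ at bounded distance from $g$. Call a coordinate \emph{movable} if it can be changed in this way, and give it a nearest vertex of $\Theta$ as its \emph{site}. The site of a bit of $\Theta$ is the initial vertex of its edge.

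We define a graph $\cQ$. A vertex consists of a position $y\in\Theta$, an element of $E$, and a value for each coordinate. An edge does one of three things:
\begin{itemize}
\item it moves $y$ along an edge of $\Theta$;
\item it adds a bit with site $y$ to the element of $E$;
\item it moves one movable coordinate with site $y$ along an edge of its tree.
\end{itemize}
This graph has bounded degree. Define $\Psi:\pi^{-1}(N_r)\to\cQ$ by sending $\omega g$ to the position $\bar g$ and the data of $\omega$. Then $\Psi$ sends adjacent points to points at bounded distance.

Conversely, suppose that $\Psi(\omega g)$ and $\Psi(\omega'g')$ are at distance at most $D$, and put $\delta=\omega^{-1}\omega'$. The following bounds depend only on $D$ and $r$. The point $g'$ is near $g$. The image of $\delta$ in $V$ is a sum of bits near $g$. The element $\phi_{h,\sigma}(\delta)$ moves $o_{h,\sigma}$ by at most $D$. Unless $h$ is near $g$, it fixes $o_{h,\sigma}$, and is then determined by the image of $\delta$ in $V$. Since $W\subset V\times\prod B_\sigma$, the element $g^{-1}\delta g$ lies in a finite set depending only on $D$ and $r$. So $d(\omega g,\omega'g')$ is bounded in terms of $D$ and $r$.

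By Proposition \ref{walls} and composition with $\Psi$, it now suffices to show that the set of vertices of $\cQ$ with $\ell(y)\ge\rho$ has walls at scale $\rho$. We use the walls of \cite{CSV}. Consider a ball of radius $\rho'\le3\rho$ about such a vertex, and let $T=B(y,\rho'+1)\subset\Theta$. Then $T$ is a tree, and its bits are linearly independent by Lemma \ref{code}(3). So on this ball they are further $\F$-valued coordinates, well defined up to adding constants. We take two kinds of walls:
\begin{enumerate}
\item[(a)] for each coordinate with site in $T$ and each edge of its tree, the wall given by the two sides of that edge;
\item[(b)] for each oriented edge of $T$ and each choice of values for the coordinates with sites in $T$ beyond it, the wall that separates from the rest those vertices that have these values and whose position is not beyond the edge.
\end{enumerate}
Only finitely many of these are non-trivial.

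Given two vertices, let $T'$ be the subtree spanned by their positions and the sites at which they differ. The number of walls separating them is twice the number of edges of $T'$, plus the sum of the distances between their coordinates. A tour of $T'$ shows that this is at least their distance in $\cQ$. It is at most $2$ for adjacent vertices. Finally, two intersecting balls of radius $\rho$ lie in one ball of radius $3\rho$, and the non-trivial walls of each are the restrictions of the walls of that larger ball. This verifies both conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\ep>0$. Proposition \ref{part} gives a partition of unity $\phi_\Lambda(x)=\nu_{\pi(x)}(\Lambda)$ on $G$ whose variation along edges is at most $\ep^2$. Each $\phi_\Lambda$ is supported in a left translate of $\pi^{-1}(N_r)$. By Proposition \ref{nbhd} and Lemma \ref{glue}(1), $G$ has a $5\ep$-map. Lemma \ref{glue}(2) now gives (1).

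The Chern character of the Dirac class of $B\Z^2$ is its fundamental class. By Lemma \ref{hom}, this is non-zero in $H_2(\Gamma;\Q)$, and hence in $H_2(G;\Q)$, since $G$ retracts onto $\Gamma$. This gives (2).

The index of the Dirac class in $K_0(C^*_r(\Z^2))$ is $\pm\Bott(a,b;1)$. The index map is natural for inclusions of groups, so (3) follows from Proposition \ref{bott}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coarse}]
Let $x\in\lim_dK_0(P_d(\Gamma))$ be the image of the Dirac class of the plane under the coarse map $\Z^2\to\Gamma$. Its index is the image of $\pm\Bott(a,b;1)$ under the inclusion of $C^*_r(\Z^2)$ in the Roe algebra.

Let $\Pi$ be the projection in $\ell^2(\Gamma)$ onto the span of the constant functions on the sets $\alpha Y_t$, for $\alpha\in\Z^2$ and $t\ge t_0$. By the uniform spectral gap, $\Pi$ is a norm limit of finite propagation operators. Its range is $\bigoplus_t\ell^2(\Z^2)$. Compress by $\Pi$ the averages over the $\cL_1$-, $\cL_2$- and $\cL_3$-edges of $\Theta$. As in Proposition \ref{ghost}, we find that $U,u,v$ lie in the Roe algebra. They define the representation of $\cD$ associated with the quotient $E\rtimes A\to\Z^2$. The inclusion of the first summand $\ell^2(\Z^2)$ covers the map $\Z^2\to\Gamma$. So the index of $x$ is zero, by Lemma \ref{swindle}.

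To see that $x$ has infinite order, fix a large $d$. Choose geodesics $\Gamma$-equivariantly between ordered pairs of points at distance at most $d$. Each ordered triangle of $P_d(\Gamma)$ then gives a cycle in the Cayley graph. There are finitely many orbits of triangles. So for some $t$, all these cycles are sums of translates of finitely many closed paths in the part of $\Theta$ of level at most $t$.

Let $C$ be the component of this part that contains $1$. Enlarging $t$, we may assume that $C$ contains the chosen geodesics along the edges of a periodic triangulation of the plane with vertex set $\Z^2$. The group $\Z^2$ acts cocompactly on $C$, because $A/\Z^2$ is locally finite. Choose an equivariant piecewise linear map $C\to\mathbb R^2$ and a point outside its image.

By Lemma \ref{hom}, there is a linear functional on the cycles of the Cayley graph that equals the winding number about this point on cycles in $C$. We take it to vanish on the other components of level at most $t$, and on all sheets other than $\Theta$. Evaluating it on triangles gives a $2$-cocycle on $P_d(\Gamma)$. This cocycle has finite support, since the map $C\to\mathbb R^2$ is proper. Its value on the fundamental cycle of the plane is the winding number of a large square, which is $\pm1$. So the Chern character of $x$ is non-zero in $P_d(\Gamma)$ for every large $d$.
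\end{proof}

\begin{thebibliography}{99}
\bibitem{ALW} N. Alon, A. Lubotzky and A. Wigderson, Semi-direct product in groups and zig-zag product in graphs: connections and applications, Proc. 42nd IEEE FOCS (2001), 630--637.
\bibitem{AS} N. Alon and J. Spencer, The Probabilistic Method, Wiley.
\bibitem{BCL} K. Ball, E. Carlen and E. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent. Math. 115 (1994), 463--482.
\bibitem{BG} B. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a and T. Schlumprecht, Expanders prevent Property (H), arXiv:2609.22416.
\bibitem{BO} N. Brown and N. Ozawa, $C^*$-Algebras and Finite-Dimensional Approximations, Amer. Math. Soc., 2008.
\bibitem{CWY} X. Chen, Q. Wang and G. Yu, The coarse Novikov conjecture and Banach spaces with Property (H), J. Funct. Anal. 268 (2015), 2754--2786.
\bibitem{CSV} Y. Cornulier, Y. Stalder and A. Valette, Proper actions of wreath products and generalizations, Trans. Amer. Math. Soc. 364 (2012), 3159--3184.
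\bibitem{DG} M. Dadarlat and E. Guentner, Uniform embeddability of relatively hyperbolic groups, J. Reine Angew. Math. 612 (2007), 1--15.
\bibitem{En} P. Enflo, Banach spaces which can be given an equivalent uniformly convex norm, Israel J. Math. 13 (1972), 281--288.
\bibitem{Gr1} M. Gromov, Problems (4) and (5), in Novikov Conjectures, Index Theorems and Rigidity, Vol. 1, Cambridge University Press, 1995, 67.
\bibitem{Gr2} M. Gromov, Random walk in random groups, Geom. Funct. Anal. 13 (2003), 73--146.
\bibitem{Gru} D. Gruber, Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations, Trans. Amer. Math. Soc. 367 (2015), 2051--2078.
\bibitem{GS} D. Gruber and A. Sisto, Infinitely presented graphical small cancellation groups are acylindrically hyperbolic, Ann. Inst. Fourier 68 (2018), 2501--2552.
\bibitem{GH} E. Guentner and N. Higson, Weak amenability of CAT(0)-cubical groups, Geom. Dedicata 148 (2010), 137--156.
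\bibitem{HS} B. Hanke and T. Schick, The strong Novikov conjecture for low degree cohomology, Geom. Dedicata 135 (2008), 119--127.
\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum--Connes conjecture, Geom. Funct. Anal. 12 (2002), 330--354.
\bibitem{Ja} R. C. James, Uniformly non-square Banach spaces, Ann. of Math. 80 (1964), 542--550.
\bibitem{KY1} G. Kasparov and G. Yu, The coarse geometric Novikov conjecture and uniform convexity, Adv. Math. 206 (2006), 1--56.
\bibitem{KY2} G. Kasparov and G. Yu, The Novikov conjecture and geometry of Banach spaces, Geom. Topol. 16 (2012), 1859--1880.
\bibitem{Laf} V. Lafforgue, Un renforcement de la propri\'et\'e (T), Duke Math. J. 143 (2008), 559--602.
\bibitem{Lu} A. Lubotzky, Discrete Groups, Expanding Graphs and Invariant Measures, Birkh\"auser, 1994.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, Combinatorica 8 (1988), 261--277.
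\bibitem{MN} M. Mendel and A. Naor, Nonlinear spectral calculus and super-expanders, Publ. Math. IH\'ES 119 (2014), 1--95.
\bibitem{O1} OpenAI, A torsion-free counterexample to reduced Baum--Connes injectivity, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, A counterexample to the coarse Novikov conjecture, preprint, September 2026, github.com/openai/math.
\bibitem{Os} D. Osajda, Small cancellation labellings of some infinite graphs and applications, Acta Math. 225 (2020), 159--191.
\bibitem{PS} T. Pytlik and R. Szwarc, An analytic family of uniformly bounded representations of free groups, Acta Math. 157 (1986), 287--309.
\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, The coarse Baum--Connes conjecture and groupoids, Topology 41 (2002), 807--834.
\bibitem{Yu} G. Yu, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, Invent. Math. 139 (2000), 201--240.
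\bibitem{Sph} A super-reflexive Banach space whose unit sphere does not uniformly embed into Hilbert space, preprint, arXiv:2612.22918.
\end{thebibliography}
\end{document}
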